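\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\e}{\varepsilon}
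\newcommand{\la}{\lambda}
\newcommand{\sdiv}{\sigma_{\mathrm{div}}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Proj}{Proj}
\numberwithin{equation}{section}

\title{Uniform K-stability of weighted blow-ups and collisions of points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that small weighted blow-ups of a polarized cscK manifold with finite automorphism group are uniformly K-stable. The admissible size and the stability constant depend on the weights only through their ratios. As a consequence, the blow-ups of any such manifold of dimension at least two at $k\geq 4$ points, with a fixed polarization, have an unbounded set of uniformly K-stable klt limits. This applies to del Pezzo surfaces of degree one. Hence the boundedness of K-stable limits of Fano manifolds does not extend to polarizations other than the anticanonical one.
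\end{abstract}

\maketitle

\begin{center}
\emph{All varieties are defined over $\C$.}
\end{center}

\section{Introduction}

This article concerns the K-stable limits of a family of polarized manifolds. For Fano manifolds with their anticanonical polarization, such limits are well understood. Boundedness \cite{Jia20}, openness \cite{BL22} and separatedness \cite{BX19} give a separated moduli space of finite type for uniformly K-stable $\Q$-Fano varieties. Later work, ending with \cite{LXZ22}, compactified it by adding the K-polystable ones.

K-stability is defined for every polarization, and in that generality it governs the existence of constant scalar curvature K\"ahler (cscK) metrics. The K-moduli conjecture (see \cite{Oda13}) asks for a similar moduli theory. Its first step is boundedness. The polarization $L$ of a singular limit $X$ is only $\Q$-Cartier, and the difficulty is to bound its index. Boundedness is known when $L=-K_X$ \cite{Jia20}, when $L=K_X$ \cite{HMX18}, and for klt limits with $K_X\equiv 0$ \cite{Bir23}.

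We show that it fails after blowing up four points on \emph{any} stable manifold. We measure stability by the threshold $\sdiv(X;L)$ of Boucksom and Jonsson \cite{BoJ23}, recalled in \S\ref{ss:div}. If $\sdiv(X;L)>0$, then $(X,L)$ is called \emph{divisorially stable}, and it is uniformly K-stable. A polarized manifold $(Y,H)$ is divisorially stable exactly when $\Aut(Y,H)$ is finite and $c_1(H)$ contains a cscK metric \cite{Li22,BoJ25}. The implication from the metric to stability, due to \cite{BoJ25}, is not used in our proofs.

\begin{maintheorem}\label{t:A}
Let $(Y,H)$ be a divisorially stable polarized manifold of dimension $n\geq 2$, and let $k\geq 4$. There are $\e_0,\sigma>0$ such that the following hold for each rational number $0<\e\leq \e_0$.
\begin{itemize}
\item[(1)] The blow-up of $Y$ at any $k$ distinct points has a cscK metric in the class of $H-\e(E_1+\dots+E_k)$.
\item[(2)] There are $\Q$-Gorenstein families $(\cX_j,\cL_j)\to T_j$, $j\geq 1$, over smooth pointed curves $0\in T_j$, whose fibers over $T_j\setminus 0$ are polarized manifolds as in (1), and whose central fibers $(X_j,L_j)$ are klt with $\sdiv(X_j;L_j)\geq \sigma$.
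\item[(3)] The $X_j$ do not form a bounded family. As $j\to\infty$, the Cartier index of $K_{X_j}$ tends to infinity and the stability threshold $\delta(X_j;L_j)$ tends to zero.
\end{itemize}
\end{maintheorem}

The manifolds in (1) form one irreducible family, with one polarization. By (2) and (3), no moduli stack of finite type contains all of their uniformly K-stable limits. This remains so if one fixes a lower bound for the stability constant.

The limits are explicit. When $k=4$, the variety $X_j$ is the weighted blow-up of a single point of $Y$ with weights
\[
\big(j^2,\ (j+1)^2,\ 2j(j+1),\ \dots,\ 2j(j+1)\big).
\]
The substance of Theorem \ref{t:A} is that one value of $\e$ works for all $j$. This follows from a uniform lower semicontinuity statement. Here $A_Y$ denotes the log discrepancy.

\begin{maintheorem}\label{t:B}
Let $(Y,H)$ be a polarized manifold of dimension $n\geq2$. Fix $0<\sigma<\sdiv(Y;H)$ and $k,R\geq 1$. There is $\e_0>0$ with the following property. Let $X\to Y$ be a weighted blow-up of at most $k$ distinct points, in any local coordinates, such that the ratio of any two weights at the same point is at most $R$. Let $E_j$ be the exceptional divisors. Then, for all rational $0<\e_j\leq\e_0$, the divisor
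\[
L=H-\sum_j \e_jA_Y(E_j)E_j
\]
is ample and $\sdiv(X;L)\geq\sigma$.
\end{maintheorem}

Taking $Y$ to be the quintic del Pezzo surface, we find the same behavior among Fano manifolds.

\begin{maintheorem}\label{t:C}
Fix a sufficiently small rational $\e>0$. Consider the smooth del Pezzo surfaces $S$ of degree one, polarized by
\[
-K_S+(1-\e)(E_1+E_2+E_3+E_4),
\]
where the $E_i$ are disjoint $(-1)$-curves. All of them admit cscK metrics. Their uniformly K-stable klt $\Q$-Gorenstein limits do not form a bounded family.
\end{maintheorem}

For $\e=1$ the polarization is anticanonical, and the limits are bounded \cite{OSS16,Jia20}.

We now describe the closest earlier work. For ordinary blow-ups at fixed points, the existence of cscK metrics is the theorem of Arezzo and Pacard \cite{AP06}. Scalar-flat local models for weighted blow-ups were constructed by Apostolov and Rollin \cite{AR17}. Boucksom, Jonsson and Trusiani \cite{BJT24} proved that coercivity of the Mabuchi functional passes to suitable resolutions. In these results the birational morphism is fixed before its size is chosen. In Theorem \ref{t:B} the order is reversed: the points may approach each other, and the orbifold groups may be arbitrarily large.

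On the algebraic side, infinite sequences of degenerations of one surface, with singularities of growing index, appear in the work of Hacking and Prokhorov \cite{HP10}, of Hacking, Tevelev and Urz\'ua \cite{HTU17}, and of Evans and Urz\'ua \cite{EU21}. Our degenerations are of this type, and the idea of producing them from an equation of Markov type comes from these papers. What we add is that they are all K-stable for a single polarization. Hashizume and Hattori \cite{HH25} observed that dimension and volume alone do not bound K-stable polarized varieties.

Our results have limits. We do not classify the K-stable degenerations of these families, and we do not decide whether they are bounded for $k\leq 3$. Nor do we construct cscK metrics on the singular varieties $X_j$.

The proof of Theorem \ref{t:B} is algebraic and has three steps.
\begin{itemize}
\item[(1)] We write the $\beta$-invariant of a divisorial measure as an integral over the levels $D_\la\leq L$ of a filtration (Proposition \ref{p:levels}). This extends the formula of Dervan and Legendre \cite{DL23} for one valuation.
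\item[(2)] When $\vol(D_\la)$ is close to $H^n$, the integrand is positive by an inequality of isoperimetric type (Proposition \ref{p:small}). Its constants do not depend on the size of the weights.
\item[(3)] The other levels define a divisorial measure on $Y$, to which we apply the stability of $Y$ (Proposition \ref{p:large}). To compare the two derivatives in the canonical direction, we replace them by difference quotients, in the spirit of \cite{DZ25}.
\end{itemize}

\section{Preliminaries}

\subsection{Conventions}
A \emph{polarization} is an ample $\Q$-Cartier $\Q$-divisor. We omit pullbacks under birational morphisms from the notation. For a klt variety $X$, we write $A_X(v)$ for the log discrepancy of a divisorial valuation $v$. The trivial valuation has log discrepancy $0$.

A \emph{$\Q$-Gorenstein family} $(\cX,\cL)\to T$ over a smooth curve is a flat projective morphism with klt fibers, such that $K_{\cX/T}$ is $\Q$-Cartier, together with a relatively ample $\Q$-Cartier $\Q$-divisor $\cL$.

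If $\Gamma$ is an effective $\Q$-divisor on a smooth variety $Y$ and $y$ is a closed point in the closure of the center of $v$, then
\begin{equation}\label{e:skoda}
v(\Gamma)\leq \mult_y(\Gamma)\,A_Y(v);
\end{equation}
see \cite[Proposition 9.5.13]{Laz04}. If $H$ is very ample and $\Gamma\sim_\Q H$, then $\mult_y\Gamma\leq H^n$.

\subsection{Volumes}\label{ss:vol}
Let $D$ be a big $\R$-divisor on a smooth projective variety $Z$ of dimension $n$. An \emph{approximation} of $D$ is an ample $\Q$-divisor $P$ on a smooth birational model over $Z$ such that $D-P$ is effective. Let $\gamma=\langle D^{n-1}\rangle\in N_1(Z)$ be the positive intersection product. We use the following results of \cite{BFJ09}.
\begin{itemize}
\item The volume is $C^1$ on the big cone, and its derivative at $D$ in a direction $\xi$ is $n\,\gamma\cdot\xi$.
\item We have $\gamma\cdot D=\vol(D)$.
\item There is a sequence of approximations with $P^n\to\vol(D)$ and $P^{n-1}\cdot\xi\to\gamma\cdot\xi$ for all $\xi\in N^1(Z)$. In particular, $\gamma\cdot G\geq0$ for each effective divisor $G$.
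\end{itemize}
Recall also that $\vol$ is locally Lipschitz on $N^1(Z)$, and that $\vol^{1/n}$ is concave on the big cone.

\begin{lemma}\label{l:vol}
Let $M$ be a nef $\R$-divisor on $Z$ such that $M-P$ is effective for every approximation $P$ of $D$. Set $g=\vol(D)$. Then $(M^{n-1}-\gamma)\cdot\xi\geq 0$ for every nef class $\xi$, and
\[
\frac{g}{nM^n}\,(M^n-g)\ \leq\ \gamma\cdot(M-D)\ \leq\ M^n-g .
\]
\end{lemma}

\begin{proof}
The first assertion follows from $M^{n-1}-P^{n-1}=(M-P)\sum_i M^iP^{n-2-i}$. Taking $\xi=M$ gives the upper bound. The Khovanskii--Teissier inequality gives $\gamma\cdot M\geq (M^n)^{1/n}g^{1-1/n}$. Since $g\leq M^n$, we obtain
\[
\gamma\cdot M-g\geq g^{1-1/n}\big((M^n)^{1/n}-g^{1/n}\big)\geq \frac1n\Big(\frac{g}{M^n}\Big)^{1-1/n}(M^n-g),
\]
which implies the lower bound.
\end{proof}

\begin{lemma}\label{l:taylor}
Let $H$ and $B$ be ample divisors on a smooth projective variety $Y$. There is a constant $C=C(Y,H,B)$ with the following property. If $D\leq H$ is a big $\R$-divisor on a smooth model of $Y$ and $h(s)=\vol(D+sB)/(H+sB)^n$, then
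\[
h(s)\geq h(0)+\frac{ns}{H^n}\Big(\gamma\cdot B-\frac{B\cdot H^{n-1}}{H^n}\vol(D)\Big)-Cs^2\big(H^n-\vol(D)\big)
\]
for all $0\leq s\leq1$.
\end{lemma}

\begin{proof}
Let $P$ be an approximation of $D$. The class $H^{n-j}-P^{n-j}$ is the product of the effective divisor $H-P$ with a sum of products of nef classes. If $bH-B$ is nef, it follows that
\[
0\leq B^j\cdot(H^{n-j}-P^{n-j})\leq b^jH^j\cdot(H^{n-j}-P^{n-j})\leq b^j(H^n-P^n).
\]
So the coefficients of the polynomial $(H+sB)^n-(P+sB)^n$ are bounded by $C(H^n-P^n)$. The same then holds for the second derivative of $(P+sB)^n/(H+sB)^n$ on $[0,1]$. This function is at most $h(s)$. Apply Taylor's formula to it and pass to the limit in $P$.
\end{proof}

\subsection{Divisorial stability}\label{ss:div}
We recall material from \cite{BoJ23}. Let $(X,L)$ be a polarized klt variety of dimension $n$. A \emph{divisorial measure} is a probability measure $\mu=\sum_{i=0}^d m_i\delta_{v_i}$, where $v_0$ is the trivial valuation and the $v_i=c_i\ord_{G_i}$, with $i\geq1$ and $c_i\in\Q_{>0}$, are distinct divisorial valuations. Choose a resolution $Z\to X$ on which the $G_i$ are prime divisors.

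For $t\in\R^{d+1}$ and $\la\in\R$, let $N_\la(t)$ be the smallest effective $\R$-divisor on $Z$ such that $v_i(N_\la(t))\geq\la-t_i$ for all $i\geq1$. For any $\la_-\leq\min_it_i$, set
\begin{equation}\label{e:S}
S_L(t)=\la_-+\frac1{L^n}\int_{\la_-}^{t_0}\vol\big(L-N_\la(t)\big)\,d\la .
\end{equation}
This is the $S$-invariant, in the sense of \cite[\S3]{BL22}, of the filtration that gives $s\in H^0(X,mL)$ the weight $\min_i(v_i(s)+mt_i)$. Set
\[
\|\mu\|_L=\sup_t\Big\{S_L(t)-\sum_i m_it_i\Big\},\qquad \Ent_X(\mu)=\sum_i m_iA_X(v_i).
\]
Valuations of mass zero do not affect these quantities. The function $L\mapsto\|\mu\|_L$ is $C^1$ and homogeneous of degree one on the ample cone. One defines
\[
\beta_{X,L}(\mu)=\Ent_X(\mu)+\frac{d}{ds}\Big|_{s=0}\|\mu\|_{L+sK_X},\qquad
\sdiv(X;L)=\inf_{\mu\neq\delta_{v_0}}\frac{\beta_{X,L}(\mu)}{\|\mu\|_L}.
\]

\begin{theorem}[\cite{BoJ23,Li22}]\label{t:div}
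Let $(X,L)$ be a polarized klt variety.
\begin{itemize}
\item[(1)] The function $\sdiv(X;\cdot)$ is continuous on the ample cone.
\item[(2)] If $\sdiv(X;L)>0$, then $(X,L)$ is uniformly K-stable. If moreover $X$ is smooth, then $c_1(L)$ contains a cscK metric.
\item[(3)] If $K_X\equiv aL$, then $\sdiv(X;L)=\delta(X;L)+a$.
\end{itemize}
\end{theorem}

\subsection{Weighted blow-ups}\label{ss:wt}
Let $x_1,\dots,x_n$ be local coordinates at a point $p$ of a smooth variety $Y$, and let $a_1,\dots,a_n$ be positive integers without common factor. Write $\fa_m$ for the ideal generated by the monomials of weight at least $m$. The weighted blow-up $X=\Proj_Y\bigoplus_m\fa_m$ has one exceptional divisor $E$, which is $\Q$-Cartier and anti-ample over $Y$. We have
\[
A_Y(E)=\sum_i a_i,\qquad (-1)^{n-1}E^n=1\big/\prod_i a_i .
\]
Locally analytically, $X$ is covered by the charts $\A^n/\mu_{a_i}$ given by $x_i=u^{a_i}$ and $x_l=u^{a_l}y_l$ for $l\neq i$. The group acts on $u$ with weight $-1$ and on $y_l$ with weight $a_l$. The quotient map is \'etale away from $u=0$, so it is crepant from $(\A^n,\{u=0\})$ to $(X,E)$.

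\begin{lemma}\label{l:wt}
Assume that $a_i\leq Ra_l$ for all $i,l$, and set $F=A_Y(E)E$.
\begin{itemize}
\item[(1)] We have $0<(-1)^{n-1}F^n\leq(nR)^n$.
\item[(2)] If $Y$ is projective and $H$ is very ample, then $H-(nR)^{-1}F$ is nef.
\item[(3)] Let $\Gamma$ be an effective $\Q$-divisor on $Y$ with $\ord_E(\Gamma)=\theta A_Y(E)$. If $v$ is a divisorial valuation whose center on $X$ lies in $E$, then
\[
v(\Gamma)\leq\theta\,v(F)+nR\,\theta\,A_X(v).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $a=\min_i a_i$, so that $A_Y(E)\leq nRa$. This gives (1).

For (2), note that $\fa_{ma}\supseteq\fm_p^m$. The sheaf $\fm_p^m(mH)$ is globally generated, and $H^0(Y,mH)\to\cO_Y/\fm_p^m$ is surjective. Hence $\fa_{ma}(mH)$ is globally generated for all $m$, and $H-aE$ is nef.

For (3), we may assume $\theta>0$. Write $\Gamma=\frac1m\operatorname{div}(s)$ near $p$, and let $\Gamma'=\Gamma-\theta F$ be the strict transform. The weighted order of $s$ is $o=m\theta A_Y(E)$. In a chart, $m\Gamma'$ is defined by $s/u^o$. The restriction of this function to $u=0$ is a nonzero polynomial in the $y_l$ of degree at most $o/a\leq mnR\theta$. By \eqref{e:skoda}, the restriction of $(nR\theta)^{-1}\Gamma'$ to $u=0$ is log canonical. Inversion of adjunction in the charts shows that $(X,E+(nR\theta)^{-1}\Gamma')$ is log canonical near $E$. In particular, $v(\Gamma')\leq nR\theta A_X(v)$.
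\end{proof}

\section{The $\beta$-invariant in terms of levels}\label{s:levels}

Keep the notation of \S\ref{ss:div}, with $d\geq1$ and $m_i>0$ for $i\geq 1$.

The supremum defining $\|\mu\|_L$ is attained. Indeed, the function to be maximized is invariant under adding a constant to all the $t_i$, and $S_L(t)-\min_it_i$ is bounded. When $m_0=0$, we first take $t_0=+\infty$, maximize in the other variables, and then choose $t_0$ large. Fix a maximizer $t$, and set
\[
N_\la=N_\la(t),\qquad D_\la=L-N_\la,\qquad g(\la)=\vol(D_\la),\qquad
\tau=\sup\{\la\leq t_0\mid g(\la)>0\}.
\]
We call the divisors $D_\la$ the \emph{levels} of $\mu$.

The coefficients of $N_\la$ are convex, nondecreasing and piecewise linear in $\la$, and they vanish for $\la\leq\la_-$. Hence $g^{1/n}$ is concave and nonincreasing on $(-\infty,\tau]$. Moreover, if $D_\la$ is pseudo-effective, then $D_{\la'}$ is big for all $\la'<\la$. So $D_\la$ is not pseudo-effective for $\tau<\la\leq t_0$. Note that $\tau=t_0$ unless $g(\tau)=0$.

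For $\la<\tau$, put $\gamma_\la=\langle D_\la^{n-1}\rangle$ and
\[
q(\la)=\gamma_\la\cdot N_\la,\qquad
e_X(\la)=\sum_{G\subseteq\Supp N_\la}A_X(G)\,\gamma_\la\cdot G,
\]
\[
\Phi(\la)=e_X(\la)+\gamma_\la\cdot K_X-\frac{K_X\cdot L^{n-1}}{L^n}\,g(\la).
\]
For $i\geq1$, set $\rho_i(\la)=n\,c_i^{-1}\gamma_\la\cdot G_i$ if $v_i(N_\la)=\la-t_i$, and $\rho_i(\la)=0$ otherwise. The $v_i$ are distinct. So for all but finitely many $\la$, each component of $N_\la$ has its coefficient determined by exactly one index $i$. For these $\la$,
\begin{equation}\label{e:rho}
\sum_{i\geq1}\rho_i=-g',\qquad \sum_{i\geq1}(\la-t_i)\rho_i=nq,\qquad \sum_{i\geq1}A_X(v_i)\rho_i=ne_X .
\end{equation}

\begin{proposition}\label{p:levels}
We have
\[
\|\mu\|_L=\frac{n}{L^n}\int_{\la_-}^\tau q(\la)\,d\la
\qquad\text{and}\qquad
\beta_{X,L}(\mu)=\frac{n}{L^n}\int_{\la_-}^\tau\Phi(\la)\,d\la .
\]
\end{proposition}

\begin{proof}
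By the above remarks and \S\ref{ss:vol}, we may differentiate \eqref{e:S} under the integral sign, both in $t$ and in $L$. Since $t$ is a maximizer,
\[
m_i=\frac{\partial S_L}{\partial t_i}(t)=\frac1{L^n}\int_{\la_-}^\tau\rho_i\,d\la\quad(i\geq1),
\qquad\text{and so}\qquad m_0=\frac{g(\tau)}{L^n}.
\]
By \eqref{e:rho}, $\Ent_X(\mu)=\frac n{L^n}\int e_X$. Using \eqref{e:rho} again and integrating by parts,
\[
L^n\sum_{i\geq0}m_it_i=\tau g(\tau)-\int_{\la_-}^\tau\la g'\,d\la-n\int_{\la_-}^\tau q\,d\la
=L^nS_L(t)-n\int_{\la_-}^\tau q\,d\la .
\]
This is the first formula.

Next, $\|\mu\|_{L+sK_X}\geq S_{L+sK_X}(t)-\sum m_it_i$, with equality at $s=0$. Both sides are differentiable at $s=0$, so their derivatives agree. The derivative of the right side is $\frac n{L^n}\int(\Phi-e_X)$.
\end{proof}

\section{Uniform lower semicontinuity}

In this section we prove Theorem \ref{t:B}. After rescaling, we may assume that $H$ is very ample. Fix $\sigma<\sigma_1<\sdiv(Y;H)$ and an integer $r\geq\sigma_1$ such that $B=rH-K_Y$ is ample.

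The letter $C$ denotes positive constants that depend only on $Y,H,k,R,\sigma_1$ and $r$. We will choose a small number $\eta>0$, and afterwards choose $\e_0$ in terms of $\eta$. The constants $C$ depend on neither choice.

Let $X$ and $L$ be as in Theorem \ref{t:B}. Put $F_j=A_Y(E_j)E_j$ and $f_j=(-1)^{n-1}F_j^n$. Then
\[
L=H-\sum_j\e_jF_j,\qquad K_X=K_Y+\sum_j\kappa_jF_j,\qquad \kappa_j=1-A_Y(E_j)^{-1}\in[\tfrac12,1].
\]
Set $s_0=1/(knR)$. By Lemma \ref{l:wt}, a divisor $M=H-\sum_j\theta_jF_j$ is nef if $0\leq\theta_j\leq s_0$ for all $j$, and ample if all these inequalities are strict. It satisfies
\begin{equation}\label{e:int}
M^n=H^n-\sum_jf_j\theta_j^n,\qquad K_X\cdot M^{n-1}=K_Y\cdot H^{n-1}+\sum_j\kappa_jf_j\theta_j^{n-1}.
\end{equation}
We take $\e_0$ small enough that $L$ is ample and
\begin{equation}\label{e:eps}
H^n-L^n\leq\frac{\eta^n}{2},\qquad
\Big|\frac{K_X\cdot L^{n-1}}{L^n}-\frac{K_Y\cdot H^{n-1}}{H^n}\Big|\leq C\e_0 .
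\end{equation}

Fix a nontrivial divisorial measure $\mu$ on $X$ and use the notation of \S\ref{s:levels}. We define the \emph{loss} at level $\la$ to be
\[
\ell(\la)=H^n-g(\la).
\]
It is continuous and nondecreasing. We also write $\Theta_\la=H-D_\la=N_\la+\sum_j\e_jF_j$.

\subsection{Multiplicities of a level}

\begin{lemma}\label{l:mult}
Fix $\la<\tau$ and write $\ell=\ell(\la)$.
\begin{itemize}
\item[(1)] For every divisorial valuation $v$, we have $v(\Theta_\la)\leq C\ell^{1/n}A_Y(v)$.
\item[(2)] There are real numbers $\e_j\leq\theta_j\leq C\ell^{1/n}$ such that $M=H-\sum_j\theta_jF_j$ has the following properties. The divisor $M-P$ is effective for every approximation $P$ of $D_\la$, and
\[
v(M-D_\la)\leq C\ell^{1/n}A_X(v)
\]
for every divisorial valuation $v$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\cS$ be the set of effective $\Q$-divisors $\Gamma\sim_\Q H$ on $Y$ whose pullback to $Z$ is at least $\Theta_\la$. Put $v(\cS)=\inf_{\Gamma\in\cS}v(\Gamma)$, so that $v(\Theta_\la)\leq v(\cS)$.

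Let $y\in Y$ be a closed point, $E_y$ the exceptional divisor of its ordinary blow-up, and $b=\ord_{E_y}(\cS)$. Since $H-E_y$ is nef,
\[
g(\la)\leq\vol(H-bE_y)\leq H^n-\min\{b,1\}^n .
\]
As $b\leq H^n$, this gives $b\leq C\ell^{1/n}$. Now \eqref{e:skoda} shows that
\begin{equation}\label{e:vS}
v(\cS)\leq C\ell^{1/n}A_Y(v)
\end{equation}
for all $v$, which proves (1).

Define $\theta_j$ by $\ord_{E_j}(\cS)=\theta_jA_Y(E_j)$. Then $\e_j\leq\theta_j\leq C\ell^{1/n}$ by \eqref{e:vS}, and each member of $\cS$ pulls back to a divisor that is at least $\sum_j\theta_jF_j$. Let $P$ be an approximation of $D_\la$ and $P'\sim_\Q P$ a general effective $\Q$-divisor. Then $P'+(H-P)$ is the pullback of a member of $\cS$. Since $P'$ is general, we get $H-P\geq\sum_j\theta_jF_j$. That is, $M-P$ is effective.

Finally, $M-D_\la=\Theta_\la-\sum_j\theta_jF_j$. If the center of $v$ on $X$ lies in no $E_j$, then $A_X(v)=A_Y(v)$ and we apply (1). If it lies in $E_j$, we apply Lemma \ref{l:wt}.3 to divisors $\Gamma\in\cS$ for which $\ord_{E_j}(\Gamma)$ tends to $\theta_jA_Y(E_j)$.
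\end{proof}

\subsection{Levels of small loss}

\begin{proposition}\label{p:small}
If $\eta$ is sufficiently small, then $\Phi(\la)\geq\sigma q(\la)$ for all $\la<\tau$ with $\ell(\la)\leq\eta^n$.
\end{proposition}

\begin{proof}
We drop $\la$ from the notation. Let $M$ and $\theta_j$ be as in Lemma \ref{l:mult}. For small $\eta$ we have $\theta_j\leq s_0/2$ and $g\geq H^n/2$. In particular, $M$ and $2M-H$ are nef, and $g\leq M^n\leq L^n$. Set
\[
\Delta=\sum_jf_j(\theta_j^{n-1}-\e_j^{n-1})\geq0 .
\]

We first bound $\Phi$ from below. By Lemma \ref{l:vol}, the class $\zeta=M^{n-1}-\gamma$ is nonnegative on nef classes, and $\zeta\cdot M\leq M^n-g$. The divisors $rH-K_Y$, $H-s_0F_j$ and $2M-H$ are nef. Therefore
\[
\zeta\cdot K_X\leq C\,\zeta\cdot H\leq 2C\,\zeta\cdot M\leq 2C(L^n-g).
\]
Using \eqref{e:int} and $\kappa_j\geq1/2$, we find
\begin{equation}\label{e:small1}
\begin{split}
\Phi&=e_X+K_X\cdot(M^{n-1}-L^{n-1})-\zeta\cdot K_X+\frac{K_X\cdot L^{n-1}}{L^n}(L^n-g)\\
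&\geq e_X+\tfrac12\Delta-C(L^n-g).
\end{split}
\end{equation}

We next bound $L^n-g$ from above. Since $\theta_j^n-\e_j^n\leq 2\theta_j(\theta_j^{n-1}-\e_j^{n-1})$, we have $L^n-M^n\leq C\eta\Delta$. Consider the divisor
\[
M-D=N-\sum_j(\theta_j-\e_j)F_j .
\]
Its coefficient along a prime divisor $G$ of $Z$ is nonpositive if $G\not\subseteq\Supp N$, and is always at most $C\eta A_X(G)$ by Lemma \ref{l:mult}. Hence Lemma \ref{l:vol} gives
\[
M^n-g\leq 2n\,\gamma\cdot(M-D)\leq C\eta\,e_X .
\]
Altogether,
\begin{equation}\label{e:small2}
L^n-g\leq C\eta\,(e_X+\Delta).
\end{equation}

By \eqref{e:small1} and \eqref{e:small2}, $\Phi\geq\big((C\eta)^{-1}-C\big)(L^n-g)$. Finally, $0\leq q\leq L^n-g$ by Lemma \ref{l:vol} applied to $L$.
\end{proof}

\subsection{The remaining levels}\label{ss:large}
Suppose that $\ell(\tau)>\eta^n$. By \eqref{e:eps} there is $\la_0\in(\la_-,\tau)$ with $\ell(\la_0)=\eta^n$. In this subsection, integrals without limits are over $[\la_0,\tau]$. Our goal is the following statement.

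\begin{proposition}\label{p:large}
If $\eta$ is sufficiently small, and $\e_0$ is sufficiently small in terms of $\eta$, then $\int\Phi\geq\sigma\int q$.
\end{proposition}

To view these levels from $Y$, set
\[
e_Y(\la)=\sum_{G\subseteq\Supp N_\la}A_Y(G)\,\gamma_\la\cdot G,\qquad
q^*(\la)=\sum_{G\subseteq\Supp N_\la}\ord_G(\Theta_\la)\,\gamma_\la\cdot G,
\]
and
\[
\bE=\int e_Y,\qquad \bQ=\int q,\qquad \bQ^*=\int q^*,\qquad
\bR=\int\Big(\gamma_\la\cdot K_Y-\frac{K_Y\cdot H^{n-1}}{H^n}\,g\Big).
\]
The definitions and Lemma \ref{l:mult}.1 give
\begin{equation}\label{e:qstar}
q\leq q^*\leq\gamma_\la\cdot H-g,\qquad q^*\leq C\ell^{1/n}e_Y .
\end{equation}

\begin{lemma}\label{l:rough}
For small $\eta$, we have
\[
\bQ\leq\bQ^*\leq C\bE,\qquad \int\ell\leq C\bQ,\qquad \eta^n(\tau-\la_0)\leq C\eta\bE,\qquad \bR\geq-C\bQ .
\]
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{e:qstar}.

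On $[\la_0,\tau)$ we have $L^n-g\geq\ell/2$ by \eqref{e:eps}. Lemma \ref{l:vol} then gives $g\ell\leq Cq$. Thus $\ell\leq Cq$ wherever $g\geq H^n/2$. The rest of $[\la_0,\tau]$, if nonempty, is an interval with right endpoint $\tau$. On its first half, $\ell\geq H^n/2$, and $g\geq2^{-n-1}H^n$ by the concavity of $g^{1/n}$. So its length is at most $C\bQ$. This proves the second assertion.

By \eqref{e:qstar}, we also have $g\,\ell^{1-1/n}\leq Ce_Y$. On the first half of $[\la_0,\tau]$, concavity gives $g\geq2^{-n}g(\la_0)$, and hence $\eta^{n-1}\leq Ce_Y$. This proves the third assertion.

Finally, Lemma \ref{l:vol} applied to $H$ gives $(H^{n-1}-\gamma_\la)\cdot K_Y\leq r(H^{n-1}-\gamma_\la)\cdot H\leq r\ell$. So the integrand of $\bR$ is at least $-C\ell$.
\end{proof}

Put $V_0=g(\la_0)=H^n-\eta^n$. We define a divisorial measure on $Y$ by
\[
\nu=\sum_{i=0}^d\nu_i\delta_{v_i},\qquad \nu_0=\frac{g(\tau)}{V_0},\qquad \nu_i=\frac1{V_0}\int\rho_i\quad(i\geq1).
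\]
It has total mass one by \eqref{e:rho}, and $\Ent_Y(\nu)=n\bE/V_0$. Set $t_i^*=t_i-v_i(H-L)$. Then
\begin{equation}\label{e:theta}
\Theta_\la=\max\{H-L,\ N_\la(t^*)\},
\end{equation}
where the maximum is taken coefficientwise on $Z$. We have $\sum_{i\geq1}(\la-t_i^*)\rho_i=nq^*$ for all but finitely many $\la$. Integrating by parts as in Proposition \ref{p:levels}, we get
\begin{equation}\label{e:mean}
\sum_i\nu_it_i^*=\la_0+\frac1{V_0}\int g-\frac{n\bQ^*}{V_0}.
\end{equation}

The next two lemmas bound the function $f(s)=\|\nu\|_{H+sB}$ from both sides. We write $\kappa=n/H^n$.

\begin{lemma}\label{l:upper}
We have $f(0)\leq\kappa\bQ^*+C\eta\bE$.
\end{lemma}

\begin{proof}
Let $W_m\subseteq H^0(Y,mH)$ be the space of sections whose divisor on $Z$ is at least $m\Theta_{\la_0}$. This graded linear series has volume $V_0$. For $u\in\R^{d+1}$, filter $W_m$ by the weight $\min_i(v_i(s)+mu_i)$. The average of the jumping numbers, divided by $m$, converges to
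\[
S_W(u)=\la'+\frac1{V_0}\int_{\la'}^{u_0}\vol\big(H-\max\{\Theta_{\la_0},N_\la(u)\}\big)\,d\la,
\qquad \la'\leq\min_iu_i .
\]

The function $S_W$ is concave. To see this, recall that any two filtrations of $W_m$ have a common adapted basis. The weight of each basis vector is concave in $u$, and the sum of the weights of any basis is at most the sum of the jumping numbers.

By \eqref{e:theta}, the integrand at $u=t^*$ is $g(\max\{\la,\la_0\})$. For each $\la<\la_0$, it is constant for $u$ near $t^*$. Differentiating as in Proposition \ref{p:levels}, we see that the gradient of $S_W$ at $t^*$ is $(\nu_0,\dots,\nu_d)$. Concavity and \eqref{e:mean} now give, for all $u$,
\begin{equation}\label{e:SW}
S_W(u)-\sum_i\nu_iu_i\leq S_W(t^*)-\sum_i\nu_it_i^*=\frac{n\bQ^*}{V_0}.
\end{equation}

The codimension of $W_m$ in $H^0(Y,mH)$ is $\eta^nm^n/n!+o(m^n)$. Therefore
\[
\vol(H-N_\la(u))\leq\vol\big(H-\max\{\Theta_{\la_0},N_\la(u)\}\big)+\eta^n .
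\]
Let $\tau(u)$ be the supremum of the $\la\leq u_0$ for which the left side is positive. Integrating up to $\tau(u)$ yields
\[
H^nS_H(u)\leq V_0S_W(u)+\eta^n\tau(u).
\]
By \eqref{e:skoda}, $\tau(u)\leq u_i+H^nA_Y(v_i)$ for each $i$. Hence $\tau(u)-\sum_i\nu_iu_i\leq C\bE$. Together with \eqref{e:SW}, this proves the lemma.
\end{proof}

\begin{lemma}\label{l:lower}
For rational $0\leq s\leq1$, we have
\[
f(s)\geq\kappa\big((1+rs)\bQ^*-s\bR\big)-C(\eta+s^2)\bE .
\]
\end{lemma}

\begin{proof}
We evaluate the supremum defining $f(s)$ at $u_i=\max\{t_i^*,\la_0\}$. Note that $u_0=t_0$. By \eqref{e:theta} and Lemma \ref{l:mult}.1,
\[
u_i-t_i^*\leq v_i(\Theta_{\la_0})\leq C\eta A_Y(v_i).
\]
So $\sum_i\nu_iu_i\leq\sum_i\nu_it_i^*+C\eta\bE$. Since $N_\la(u)\leq\Theta_\la$ and $\min_iu_i\geq\la_0$, we also have
\[
S_{H+sB}(u)\geq\la_0+\int h_\la(s)\,d\la,\qquad\text{where}\quad h_\la(s)=\frac{\vol(D_\la+sB)}{(H+sB)^n}.
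\]
Combine these two inequalities with \eqref{e:mean}. Replacing $V_0$ by $H^n$ costs at most $C\eta^n(\tau-\la_0)\leq C\eta\bE$, by Lemma \ref{l:rough}. We obtain
\[
f(s)\geq\kappa\bQ^*+\int\big(h_\la(s)-h_\la(0)\big)\,d\la-C\eta\bE .
\]
As $B=rH-K_Y$, Lemma \ref{l:taylor} bounds the integral from below by
\[
\kappa s\Big(r\int(\gamma_\la\cdot H-g)-\bR\Big)-Cs^2\int\ell .
\]
We conclude by \eqref{e:qstar} and Lemma \ref{l:rough}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:large}]
By Theorem \ref{t:div}.1, there is $0<s_1\leq1$, independent of $X$ and $\mu$, such that $\sdiv(Y;H+sB)\geq\sigma_1$ for $0\leq s\leq s_1$. We have
\[
(1+rs)B=r(H+sB)-K_Y .
\]
The homogeneity of $\|\nu\|$ in the polarization therefore gives, on $[0,s_1]$,
\[
(1+rs)f'(s)=rf(s)+\Ent_Y(\nu)-\beta_{Y,H+sB}(\nu)\leq(r-\sigma_1)f(s)+\Ent_Y(\nu).
\]
Here $\Ent_Y(\nu)\leq(\kappa+C\eta)\bE$, and $f(0)\leq C\bE$ by Lemmas \ref{l:rough} and \ref{l:upper}. Gronwall's inequality and Lemma \ref{l:upper} give
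\[
f(s)\leq\kappa\big((1+rs-\sigma_1s)\bQ^*+s\bE\big)+C(\eta+s^2)\bE .
\]
Choose $\eta$ so that $s=\sqrt\eta$ is rational and at most $s_1$. Comparing with Lemma \ref{l:lower} and dividing by $\kappa s$, we get
\[
\bE+\bR\geq\sigma_1\bQ^*-C\sqrt\eta\,\bE .
\]
By Lemma \ref{l:rough}, $\bQ^*\geq\bQ$ and $\bE\leq(\bE+\bR)+C\bQ$. Hence
\[
(1+C\sqrt\eta)(\bE+\bR)\geq(\sigma_1-C\sqrt\eta)\bQ .
\]
For small $\eta$, we conclude that $\bE+\bR\geq\frac12(\sigma+\sigma_1)\bQ$.

It remains to return to $X$. The divisor $K_{X/Y}$ is effective, and $A_Y(G)=A_X(G)+\ord_G(K_{X/Y})$. Hence $e_X+\gamma_\la\cdot K_{X/Y}\geq e_Y$. By \eqref{e:eps},
\[
\int\Phi\geq\bE+\bR-C\e_0(\tau-\la_0).
\]
Lemma \ref{l:rough} gives $\tau-\la_0\leq\eta^{-n}\int\ell\leq C\eta^{-n}\bQ$. So $\int\Phi\geq\sigma\bQ$ once $\e_0\eta^{-n}$ is small enough.
\end{proof}

\subsection{Proof of Theorem \ref{t:B}}

\begin{proof}
Choose $\eta$, and then $\e_0$, so that \eqref{e:eps} and Propositions \ref{p:small} and \ref{p:large} hold. These choices depend only on $Y,H,k,R$ and $\sigma$.

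Let $\mu$ be a nontrivial divisorial measure on $X$. If $\ell(\tau)\leq\eta^n$, then Proposition \ref{p:small} applies on all of $[\la_-,\tau)$. Otherwise it applies on $[\la_-,\la_0]$, and Proposition \ref{p:large} applies on $[\la_0,\tau]$. In both cases,
\[
\int_{\la_-}^\tau\Phi\,d\la\geq\sigma\int_{\la_-}^\tau q\,d\la .
\]
By Proposition \ref{p:levels}, this says that $\beta_{X,L}(\mu)\geq\sigma\|\mu\|_L$.
\end{proof}

\section{Collisions of points}

\subsection{The weights}
Consider positive integers $a,b$ satisfying
\begin{equation}\label{e:markov}
w^2=kab,\qquad\text{where } w=a+b-1 .
\end{equation}
A prime dividing both $a$ and $b$ would divide both $w$ and $w+1$. So $a$ and $b$ are coprime.

\begin{lemma}\label{l:markov}
Let $k\geq4$. Define $b_0=0$, $b_1=1$ and $b_{j+1}=(k-2)b_j-b_{j-1}+2$. This sequence is strictly increasing. For each $j\geq1$, the pair $(a,b)=(b_j,b_{j+1})$ solves \eqref{e:markov} and satisfies $a\leq b\leq w\leq ka$.
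\end{lemma}

\begin{proof}
The first assertion follows by induction from
\[
b_{j+1}-b_j=(b_j-b_{j-1})+(k-4)b_j+2.
\]
For fixed $a$, equation \eqref{e:markov} is quadratic in $b$, and its roots sum to $(k-2)a+2$. The equation is symmetric and holds for $(0,1)$. So it holds for every pair of consecutive terms. Finally, $b\leq w$ gives $w^2=kab\leq kaw$.
\end{proof}

\begin{remark}
For $k=4$ we get $b_j=j^2$. For $k\leq3$, equation \eqref{e:markov} implies $(4-k)ab<2(a+b)$. Since the ratio of $a$ and $b$ is at most $k$, there are then only finitely many solutions.
\end{remark}

\subsection{The degenerations}

\begin{lemma}\label{l:plane}
Let $(a,b)$ solve \eqref{e:markov}. There are a smooth pointed curve $0\in T$, morphisms $p_1,\dots,p_k:T\to\A^2$ sending $0$ to the origin, and a finitely generated graded sequence of ideals $\cI_m$ on $\A^2\times T$ such that:
\begin{itemize}
\item[(1)] each subscheme $V(\cI_m)$ is finite and flat over $T$;
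\item[(2)] over $t\neq0$, the points $p_i(t)$ are distinct and $\cI_m$ restricts to $\prod_i\fm_{p_i(t)}^m$;
\item[(3)] over $0$, $\cI_m$ restricts to the ideal $\fa_{mw}$ for the weights $(a,b)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $W_0$ be the weighted blow-up of $\bP^2$ at the origin of $\A^2$ with weights $(a,b)$. It is a projective toric surface, so $-K_{W_0}$ is big. Also $K_{W_0/\bP^2}=wE$, so
\[
K_{W_0}^2=9-\frac{w^2}{ab}=9-k .
\]

The singularities of $W_0$ are $\frac1a(1,-b)$ and $\frac1b(1,-a)$. By \eqref{e:markov}, $a$ divides $(1-b)^2$. Hence $a$ divides $h^2$, where $h=\gcd(a,1-b)$. Put $l=a/h$, $d=h^2/a$ and $c=(1-b)/h$. Then
\[
\tfrac1a(1,-b)=\tfrac1{dl^2}(1,dlc-1),\qquad\gcd(c,l)=1 .
\]
So this point is smooth or a T-singularity \cite[Proposition 3.10]{KSB88}. By symmetry, the same holds for the other point.

A projective surface with T-singularities and big anticanonical divisor has a $\Q$-Gorenstein smoothing \cite[Proposition 3.1]{HP10}. Since $H^2(W_0,\cO_{W_0})=0$, line bundles extend to deformations. So we may take a projective smoothing $\cW\to T$ over a smooth pointed curve, to which $\cO_{\bP^2}(1)$ extends. This bundle has no higher cohomology on $W_0$, so its three sections extend as well. After shrinking $T$, they define a morphism
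\[
\varphi:\cW\to\bP^2\times T
\]
that is birational on each fiber. We may assume that $-K_\cW$ is $\varphi$-ample, because this holds over $0$.

For $t\neq0$, each curve of the smooth surface $W_t$ contracted by $\varphi$ is $K$-negative, and thus a $(-1)$-curve. By negative definiteness these curves are disjoint. Since $K_{W_t}^2=9-k$, the surface $W_t$ is the blow-up of $k$ distinct points. These points tend to the origin, as $\varphi$ is an isomorphism near $(\bP^2\setminus\{0\})\times\{0\}$. After a finite base change and further shrinking, they are given by morphisms $p_i:T\to\A^2$.

Let $K_\varphi=K_\cW-\varphi^*K_{\bP^2\times T}$, and set $\cI_m=\varphi_*\cO_\cW(-mK_\varphi)$. This graded sequence is finitely generated, since $-K_\varphi$ is $\varphi$-ample. The variety $\cW$ is klt by inversion of adjunction. So $\cO_\cW(-mK_\varphi)$ is Cohen--Macaulay \cite[Corollary 5.25]{KM98}, and its restriction to each fiber $W_t$ is $\cO_{W_t}(-mK_{W_t/\bP^2})$. By Kawamata--Viehweg vanishing, $R^1\varphi_*\cO_\cW(-mK_\varphi)=0$. Therefore
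\[
\cI_m\otimes\C(t)=\varphi_*\cO_{W_t}(-mK_{W_t/\bP^2})\subseteq\cO_{\bP^2}
\]
for every closed point $t\in T$, where $\C(t)$ is its residue field. This gives (1), (2) and (3).
\end{proof}

\begin{proposition}\label{p:degen}
Let $p$ be a point of a smooth projective variety $Y$ of dimension $n\geq2$. Let $U\subseteq Y^k$ be a dense open set, and let $(a,b)$ solve \eqref{e:markov}. There are a smooth pointed curve $0\in T$, a projective birational morphism $\cX\to Y\times T$ with $\cX$ normal and flat over $T$, and a $\Q$-Cartier divisor $\cE$ on $\cX$, such that:
\begin{itemize}
\item[(1)] for $t\neq0$, the fiber $X_t$ is the blow-up of $k$ distinct points forming an element of $U$, and $\cE|_{X_t}$ is the sum of the exceptional divisors;
\item[(2)] $X_0$ is a weighted blow-up of $p$ with weights $(a,b,w,\dots,w)$, and $\cE|_{X_0}=wE$;
\item[(3)] $K_\cX=K_{Y\times T}+(n-1)\cE$.
\end{itemize}
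\end{proposition}

\begin{proof}
We first work on $\A^n=\A^2\times\A^{n-2}$, with coordinates $z$ on the second factor. With $\cI_m$ as in Lemma \ref{l:plane}, put
\[
\cJ_m=\sum_{j=0}^m\cI_j\cdot(z)^{m-j}.
\]
This graded sequence is finitely generated. The quotient
\[
\cO_{\A^n\times T}/\cJ_m=\bigoplus_{|\alpha|<m}z^\alpha\,\cO_{\A^2\times T}/\cI_{m-|\alpha|}
\]
is finite and flat over $T$. Over $t\neq0$, the ideal $\cJ_m$ restricts to the $m$-th power of the ideal of the points $p_i(t)\in\A^2\times\{0\}$. Over $0$, it restricts to $\fa_{mw}$ for the weights $(a,b,w,\dots,w)$. Fix $m$ such that $\cJ_{ml}=\cJ_m^l$ for all $l$, and write $\cJ=\cJ_m$.

We now move $\cJ$ to $Y\times T$. Let $t$ also denote a local parameter at $0\in T$. Choose local coordinates at $p$, which give an \'etale map $\psi$ from a neighborhood of $p$ to $\A^n$. For any polynomial map $P:\A^n\to\A^n$, the map $(x,t)\mapsto(x+tP(x),t)$ is \'etale at $(0,0)$ and is the identity over $t=0$. Together with $\psi$, it identifies the henselizations of $\A^n\times T$ at $(0,0)$ and of $Y\times T$ at $(p,0)$. The scheme $V(\cJ)$ is finite over $T$ and has a single point over $0$. So, after replacing $T$ by an \'etale neighborhood of $0$, it corresponds to a closed subscheme of $Y\times T$. We denote its ideal again by $\cJ$.

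For $t\neq0$, this subscheme is supported at $k$ points, whose images under $\psi$ are $p_i(t)+tP(p_i(t))$. The image of $Y^k\setminus U$ under $\psi^k$, where this map is defined, lies in a hypersurface of $(\A^n)^k$. By interpolation at one value of $t$, we can choose $P$ so that the above $k$-tuple avoids this hypersurface for general $t$. After shrinking $T$, the points form an element of $U$ for all $t\neq0$.

Let $\cX$ be the blow-up of $\cJ$, and define $\cE$ by $\cJ\cO_\cX=\cO_\cX(-m\cE)$. All the schemes $V(\cJ^l)$ are flat over $T$. Hence $\cX$ is flat over $T$, and the blow-up commutes with passing to fibers. This proves (1) and (2). The fibers are normal, so $\cX$ is normal. Finally, $X_0$ is irreducible and birational to $Y$. So every exceptional divisor of $\cX\to Y\times T$ dominates $T$, and (3) may be checked over $T\setminus0$.
\end{proof}

\subsection{Proofs of Theorems \ref{t:A} and \ref{t:C}}

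\begin{proof}[Proof of Theorem \ref{t:A}]
Fix $0<\sigma<\sdiv(Y;H)$, and let $\e_0$ be given by Theorem \ref{t:B} with $R=k$. Let $0<\e\leq\e_0$ be rational.

For the ordinary blow-up of $k$ points, we apply Theorem \ref{t:B} with all sizes equal to $\e/n$. Statement (1) then follows from Theorem \ref{t:div}.2.

For $j\geq1$, let $(a,b)=(b_j,b_{j+1})$ be as in Lemma \ref{l:markov}. Let $\cX_j\to T_j$ be a family given by Proposition \ref{p:degen}, and set $\cL_j=H-\e\cE$. The weights $(a,b,w,\dots,w)$ have ratios at most $k$. On the central fiber,
\[
L_j=H-\e wE=H-\frac{\e w}{(n-1)w+1}\,A_Y(E)E .
\]
By Theorem \ref{t:B}, $L_j$ is ample and $\sdiv(X_j;L_j)\geq\sigma$. So $\cL_j$ is ample on every fiber, and the family is $\Q$-Gorenstein by Proposition \ref{p:degen}.3. This proves (2).

The charts of \S\ref{ss:wt} show that $mE$ can be Cartier only if both $a$ and $b$ divide $m$. Since $K_{X_j}=K_Y+(n-1)wE$, the Cartier index of $K_{X_j}$ is at least
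\[
\frac{ab}{(n-1)w}=\frac{w}{(n-1)k},
\]
which tends to infinity.

The variety $X_j$ has a point of type $\frac1b(a,-1,w,\dots,w)$. This action is free in codimension one, since $a$ is prime to $b$. So the smooth locus of a small neighborhood of the point has fundamental group $\Z/b$. In a projective family of finite type, the pairs formed by a fiber and its singular locus have only finitely many homeomorphism types \cite{Ver76}. As $b\to\infty$, the $X_j$ cannot all occur in such a family.

Finally, this point has normalized volume $n^n/b$. The inequality
\[
\delta(X;L)^n\,L^n\leq(1+1/n)^n\,\widehat{\vol}(x,X)
\]
of \cite[Theorem D]{BlJ20} gives $\delta(X_j;L_j)^nL_j^n\leq(n+1)^n/b$. Since $L_j^n=H^n-k\e^n$ is independent of $j$, we get $\delta(X_j;L_j)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:C}]
Let $Y$ be the smooth del Pezzo surface of degree five, and let $H=-K_Y$. We have $\delta(Y;H)>1$ by \cite{PW18}. So $(Y,H)$ is divisorially stable by Theorem \ref{t:div}.3.

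Contracting four disjoint $(-1)$-curves on a smooth del Pezzo surface $S$ of degree one gives $Y$, and
\[
H-\e(E_1+\dots+E_4)=-K_S+(1-\e)(E_1+\dots+E_4).
\]
Conversely, the quadruples of points whose blow-up is a del Pezzo surface form a dense open set $U\subseteq Y^4$. Now run the proof of Theorem \ref{t:A} with $k=4$, using this $U$ in Proposition \ref{p:degen}.
\end{proof}

\end{document}
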